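\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\Bbbk}
\newcommand{\TT}{\mathbb T}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\Sl}{\mathfrak{sl}}
\newcommand{\hU}{\widehat U}
\newcommand{\hQ}{\widehat Q}
\newcommand{\hI}{\hat I}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\bT}{\mathbf T}
\newcommand{\bY}{\mathbf Y}
\newcommand{\im}{\mathrm{im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\lcm}{lcm}

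\begin{document}

\title[Centres of quantum affine algebras and superalgebras]{The centres of completed quantum affine algebras and superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the centre of the completed quantum affine algebra of every affine type, twisted or untwisted, at every level. At the critical level, the Fourier coefficients of the Reshetikhin--Semenov-Tian-Shansky fields of the fundamental modules are free topological generators, and the centre is realised by $q$-characters written in commuting vertex operators. This is a quantum analogue of the Feigin--Frenkel theorem. There is a centre of the same kind at each level which differs from the critical one by a root of unity, and at all other levels the centre is trivial. We deduce the centres of the quantum affine superalgebras of the series $\osp(1|2n)^{(1)}$, $\Sl(1|2n)^{(2)}$ and $\osp(2|2n)^{(2)}$.
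\end{abstract}

\subjclass[2020]{17B37, 17B67, 81R10}
\keywords{Quantum affine algebras; quantum affine superalgebras; critical level; centre; $q$-characters}

\maketitle
\tableofcontents

\section{Introduction}

Two kinds of representations of quantum affine algebras and superalgebras are used in mathematical physics. The finite dimensional ones produce solutions of the Yang--Baxter equation, and the highest weight ones are realised by vertex operators. Xu and Zhang \cite{XZ1} developed both kinds for the affine Lie superalgebras
\begin{equation}\label{eq:series}
\osp(1|2n)^{(1)},\qquad \Sl(1|2n)^{(2)},\qquad \osp(2|2n)^{(2)},
\end{equation}
and drew attention to representations that have no classical limit. The link between the two kinds is the centre. A finite dimensional module $V$ of a quantum affine algebra gives a field $T_V(z)$ acting on highest weight modules, and at the critical level this field commutes with the whole algebra. The construction is due to Reshetikhin and Semenov-Tian-Shansky \cite{RS}; see also Ding and Etingof \cite{DE}.

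For affine Lie algebras, the centre at the critical level was determined by Feigin and Frenkel \cite{FF}, and their theorem underlies the Gaudin model and much of the geometric Langlands programme. A quantum version has been expected since the work of Frenkel and Reshetikhin \cite{FR1,FR2}, who related the fields $T_V(z)$ to $q$-characters and deformed $W$-algebras. Ding and Etingof showed, in untwisted types, that these fields produce all singular vectors of a generic Verma module. Explicit formulae in type $A$ were found in \cite{FJMR,JLM}. We know of no proof that the fields exhaust the centre. Verma modules alone cannot decide this, because half of the Fourier coefficients act on them by zero.

In this paper we determine the centre for all affine Lie algebras and for the series \eqref{eq:series}, at all levels. The results and the methods are as follows.

\smallskip
\noindent{\bf 1.1.}
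Let the canonical central element act by a scalar $\kappa$, let $\kappa_{\rm cr}$ be its critical value, and put $\zeta=(\kappa/\kappa_{\rm cr})^2$. We use the completion by degree, which acts on the category $\mathcal O$. The main result is Theorem \ref{th:main}.
\begin{itemize}
\item If $\zeta=1$, the centre is a completed polynomial algebra on the Fourier coefficients of the fields of the fundamental modules.
\item If $\zeta$ is any other root of unity, the centre is again a completed polynomial algebra. Its generators are twisted traces over modules which are invariant under rotation of the spectral parameter by $\zeta$. These levels have no classical counterpart.
\item If $\zeta$ is not a root of unity, the centre consists of the scalars.
\end{itemize}
Theorem \ref{th:miura} embeds the centre in an algebra of commuting vertex operators, in such a way that at the critical level $T_V(z)$ becomes the $q$-character of $V$.

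\smallskip
\noindent{\bf 1.2.}
The proof attaches to a central element a leading term, which is a tensor product of singular vectors of generic Verma modules. This term is a combination of the leading terms of monomials in the known generators, and its coefficients are rational functions of the highest weight. We show that the coefficients are invariant under the Weyl group. The main point is then to show that they have no poles. We do this with the $q$-adic valuation: the relevant Jacobians are congruent to invertible diagonal matrices on a whole closed Weyl chamber, and this chamber meets every Weyl group orbit.

Some of the ideas have precedents. The description of generic singular vectors extends that of \cite{DE}. The use of embeddings of Verma modules follows the proof of the Harish-Chandra theorem \cite[Chapter 6]{Ja}; compare Kac \cite{Ka}. The passage to a good chamber is analogous to the use of antidominant weights in \cite{FG}.

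\smallskip
\noindent{\bf 1.3.}
The superalgebras \eqref{eq:series} are treated in Theorem \ref{th:super}, by means of the quantum correspondences of \cite{Zh,XZ2,XZ1}. For the two twisted series at the critical level, one generating field anticommutes with the odd generators. It comes from a spinor module, and the centre is the part of the completed polynomial algebra which is even in this field.

Three matters are left open. We describe the centre as a commutative topological algebra, and do not compare its Poisson bracket with that of \cite{FR1}. We do not treat the finer topology used in type $A$ in \cite{FJMR}. Nor do we treat superalgebras with isotropic roots, for which the loop structure that we need is not available in general; see \cite{BFK,DM}.

\smallskip
Throughout, $\K$ is an algebraically closed field of characteristic zero, and $q\in\K$ is transcendental over $\mathbb Q$, with a fixed system of rational powers. For example, $\K$ may be the algebraic closure of $\mathbb C(q)$. We fix a valuation $\val:\K^*\to\mathbb R$ which is trivial on $\mathbb Q^*$ and satisfies $\val q=1$.

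\section{Completed quantum affine algebras and their central fields}

\subsection{The algebras}
Let $\g$ be an affine Lie algebra of type $X_N^{(r)}$, with simple roots $\alpha_j$, $j\in\hI=\{0\}\cup I$, and primitive null root $\delta$. We choose the node $0$ as in \cite{Da2}, so that $\delta=\alpha_0+\theta$ with $\theta\in Q=\bigoplus_{i\in I}\Z\alpha_i$. In type $A_{2n}^{(2)}$ this means that $\alpha_0$ is long. Let $\hQ=Q\oplus\Z\delta$, and let $Q_+$ and $\hQ_+$ be the positive cones. We write $\gamma=\bar\gamma+(\deg\gamma)\delta$ with $\bar\gamma\in Q$. Let $W$ be the finite Weyl group, let $q_j=q^{(\alpha_j,\alpha_j)/2}$, and let $\rho$ be the linear form with $\rho(\alpha_j)=(\alpha_j,\alpha_j)/2$ for all $j\in\hI$. Put
\[
P=\{\nu\in Q\otimes\mathbb Q\mid(\nu,\alpha_j^\vee)\in\Z\ \text{ for all }j\in\hI\}.
\]
The dominant cone of $P$ is freely generated by elements $\omega_i$, $i\in I$. These are the usual fundamental weights, except that the spinor weight is doubled in type $A_{2n}^{(2)}$.

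Set $r_i=r$ if $\alpha_i$ is long and $\g$ is not of type $A_{2n}^{(2)}$, and $r_i=1$ otherwise. The root $\theta$ is the highest root if $r=1$, twice the highest short root in type $A_{2n}^{(2)}$, and the highest short root in the other types. In each case
\begin{equation}\label{eq:lattice}
\text{the orbit $W\theta^\vee$ spans the lattice }\ \bigoplus_{i\in I}\Z\, r_i\omega_i^*,
\end{equation}
where $(\omega_i^*)$ is the basis dual to $(\omega_i)$.

The algebra $U_q(\g)$ has generators $e_j,f_j$ $(j\in\hI)$ and $k_\nu$ $(\nu\in P\oplus\Z\delta)$, subject to the Drinfeld--Jimbo relations with $k_j=k_{\alpha_j}$. Its co-multiplication is
\[
\Delta(e_j)=e_j\otimes1+k_j\otimes e_j,\qquad \Delta(f_j)=f_j\otimes k_j^{-1}+1\otimes f_j,\qquad\Delta(k_\nu)=k_\nu\otimes k_\nu .
\]
Fix a \emph{level} $\kappa\in\K^*$, and put
\[
U=U_q(\g)/(k_\delta-\kappa),\qquad \zeta=\kappa^2q^{2\rho(\delta)} .
\]
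The level is \emph{critical} if $\zeta=1$. The algebra $U$ is graded by $\hQ$, and has the triangular decomposition $U=U^-U^0U^+$, where $U^0\cong\K[P]$. We regard $U^0$ as the ring of functions on the torus $\TT$ of its characters, and use the elements
\[
p^\nu=q^{-2\rho(\nu)}k_{-2\nu}\in U^0\qquad(\nu\in P\oplus\Z\delta).
\]
Note that $p^\delta=\zeta^{-1}$.

The \emph{completed quantum affine algebra} is
\[
\hU=\bigoplus_{\gamma\in\hQ}\ \prod_{\mu\in\hQ_+}U^-_{\gamma-\mu}\,U^0\,U^+_\mu .
\]
It acts on every $U$-module in which each vector is killed by almost all $U^+_\mu$, and these modules separate its elements. Let $\cZ$ be its centre. The anti-involution $\omega$ which exchanges $e_j$ with $f_j$ and fixes $k_\nu$ extends to $\hU$.

For the application to superalgebras we need a slightly wider notion. Given a character $\epsilon:\hQ\to\{\pm1\}$, call $C\in\hU$ \emph{$\epsilon$-central} if $xC=\epsilon(\wt x)Cx$ for all homogeneous $x\in U$. The homogeneous components of such an element are $\epsilon$-central, and their weights lie in $\Z\delta$ because they commute with $U^0$.

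\subsection{Some known facts}

\subsubsection{The universal $R$-matrix}
Let $\langle\ ,\ \rangle$ be the Drinfeld pairing of $U^+$ with $U^-$. Let $(x_a)$ and $(y_a)$ be dual homogeneous bases, and put $\gamma_a=\wt x_a$. The universal $R$-matrix is $\Theta=\sum_a x_a\otimes y_a$ multiplied on the right by a Cartan factor. We have $\sum_a\omega(y_a)\otimes\omega(x_a)=\Theta$; see \cite[6.16]{Ja} and \cite[1.2]{Lu}.

The following is due to Beck \cite{Be} and Damiani \cite{Da1,Da2}; a summary for untwisted types is given in \cite[\S2]{FJMM}. Multiplication gives bijections
\[
U^\pm_>\otimes U^\pm_\im\otimes U^\pm_<\longrightarrow U^\pm .
\]
Here $U^\pm_>$ and $U^\pm_<$ are the subalgebras generated by the root vectors of weights $\pm\gamma$, where $\gamma$ runs over the positive real roots with $\bar\gamma\in Q_+$ and with $\bar\gamma\in-Q_+$ respectively. The subalgebra $U^+_\im$ is a polynomial algebra on Drinfeld generators $h_i[n]$ of weight $n\delta$, where $i\in I$ and $n\in r_i\Z_{>0}$. The subalgebra $U^-_\im$ is a polynomial algebra on dual generators $\eta_i[n]$ of weight $-n\delta$. Furthermore
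\begin{equation}\label{eq:Theta}
\Theta=\Theta_>\,\exp\Big(\sum_{i,n}h_i[n]\otimes\eta_i[n]\Big)\,\Theta_<,
\end{equation}
where $\Theta_>$ and $\Theta_<$ are series in $U^+_>\otimes U^-_>$ and $U^+_<\otimes U^-_<$ with constant term $1$.

Let $\varpi:U^\pm\to U^\pm_\im$ be the projection which applies the co-unit to the two outer factors. By considering weights, we see that for $x\in U^\pm_{\pm\gamma}$,
\begin{equation}\label{eq:varpi}
\varpi(xU^\pm)=0\ \text{ if }\bar\gamma\notin-Q_+,\qquad \varpi(U^\pm x)=0\ \text{ if }\bar\gamma\notin Q_+ .
\end{equation}
In a product of basis elements of total weight in $\Z\delta$, one outer factor is trivial if and only if the other is. Hence $\varpi$ is multiplicative on elements with weights in $\Z\delta$.

\subsubsection{Finite dimensional modules}
By a finite dimensional module we mean a finite dimensional $U_q(\g)$-module $V$ of type $\mathbf 1$. Thus $k_\delta$ acts by $1$ and the weights lie in $P$. For $c\in\K^*$, let $V(c)$ be the module on which $x$ acts by $c^{\deg x}x$. We need the following facts, which are proved in \cite{CP1,FR2,FM} for untwisted types and in \cite{CP2,He} for twisted types.

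\begin{enumerate}
\item[(F1)] The $h_i[n]$ and $\eta_i[n]$ commute on $V$. Their joint generalised eigenvalues, called $\ell$-weights, are encoded by Laurent monomials $\xi=\prod Y_{i,a}^{\xi_{i,a}}$, where $i\in I$ and $a\in\K^*$. One has $\wt\xi=\sum\xi_{i,a}\omega_i$ and
\[
\xi(h_i[n])=b_{i,n}\sum_a\xi_{i,a}a^{n/r_i},\qquad
\xi(\eta_j[n])=\sum_{i,a}b'_{ij,n}\,\xi_{i,a}a^{-n/r_i},
\]
with constants $b_{i,n}\ne0$ and invertible matrices $(b'_{ij,n})$ indexed by the nodes with $r_i\mid n$. Passing from $V$ to $V(c)$ replaces $Y_{i,a}$ by $Y_{i,c^{r_i}a}$.

\item[(F2)] The simple modules are classified by their highest $\ell$-weights, which are the monomials with non-negative exponents. Each is a subquotient of the corresponding tensor product of the fundamental modules $V_{i,a}$, whose highest $\ell$-weights are the $Y_{i,a}$. The $\ell$-weights of a tensor product are the products of those of the factors.

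\item[(F3)] Define the \emph{height} of $(i,a)$, and of $Y_{i,a}$, to be $\val(a)/r_i$. The simple $\ell$-roots can be indexed as $A_{i,a}$ in such a way that $A_{i,a}Y_{i,a}^{-1}$ involves only variables of greater height than $Y_{i,a}$. (In untwisted types this is the usual $A_{i,aq_i}$.) Every $\ell$-weight of a simple module is the highest one times a product of factors $A_{j,a}^{-1}$.

\item[(F4)] Let $j\in I$. Every $\ell$-weight of $V$ has the form $\xi'\prod_{a\in S}A_{j,a}^{-1}$, where $\xi'$ is an $\ell$-weight of $V$ with all $\xi'_{j,a}\geq0$, and $S$ is a multiset in which any element $a$ of least height occurs at most $\xi'_{j,a}$ times.
\end{enumerate}

Property (F4) is the decomposition of $V$ over the rank one subalgebra at the node $j$. Its simple modules are subquotients of tensor products of modules with characters $Y_a(1+A_a^{-1})$ or, for $A_2^{(2)}$, with characters $Y_a(1+A_a^{-1}+A_a^{-1}A_{a'}^{-1})$, where $a'$ is higher than $a$.

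\subsection{The central fields}
Let $V$ be a finite dimensional module with an invertible operator $\phi$ such that
\begin{equation}\label{eq:phi}
\phi\,x=\zeta^{-\deg x}\,x\,\phi\qquad\text{for all homogeneous }x\in U_q(\g).
\end{equation}
At the critical level we may take any $V$, with $\phi=1$. Define $T_V(z)=\sum_{n\in\Z}T_V[n]z^n$ by
\begin{equation}\label{eq:T}
T_V[n]=\sum_{\nu\in P}\ \sum_{\gamma_b-\gamma_a=n\delta}q^{-2\rho(\nu)}\tr_{V_\nu}(x_by_a\phi)\ y_b\,k_{\gamma_a-\nu}\,x_a\,k_{-\nu}.
\end{equation}
This is an element of $\hU$ of weight $-n\delta$. For $\zeta=1$ the next result is that of \cite{RS,DE}.

\begin{prop}\label{prop:central}
All the $T_V[n]$ are central.
\end{prop}

\begin{proof}
Let $\mathbf V=V[z^{\pm1}]$, on which $x$ acts by $z^{\deg x}x$, and give $z^nV_\nu$ the weight $\nu+n\delta$. Let $M$ be a $U$-module in which each vector is killed by almost all $U^+_\mu$. On $M\otimes\mathbf V$ the Cartan factor of the $R$-matrix is $\Pi(m\otimes w)=k_{-\wt w}m\otimes w$. Hence the operator
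\[
\Theta_{21}\Pi\,\Theta\,\Pi:\ M\otimes\mathbf V\longrightarrow(M\otimes V)((z))
\]
commutes with $\Delta(U_q(\g))$. By \eqref{eq:phi}, the map $\tilde\phi(z^nw)=\zeta^nz^n\phi(w)$ is a module automorphism of $\mathbf V$. Put
\[
X=\Theta_{21}\Pi\,\Theta\,\Pi\,(1\otimes\tilde\phi\,q^{-2\rho}),
\]
where $q^{-2\rho}$ multiplies $w$ by $q^{-2\rho(\wt w)}$. Moving $z$ through $X$ produces the factor $\kappa^{-2}\zeta q^{-2\rho(\delta)}=1$. So $X$ is linear over $\K[z^{\pm1}]$, and its trace over $V$ is $T_V(z)$.

Let $x$ be $e_j$ or $f_jk_j$, of weight $\pm\alpha_j$. Then $\Delta(x)=x\otimes1+k_j\otimes x$, and therefore
\[
(x\otimes1+k_j\otimes x)X=X(x\otimes1+q_j^{\pm2}k_j\otimes x).
\]
Write $X=\sum_\gamma X_\gamma\otimes B_\gamma$, with $X_\gamma\in\hU$ of weight $\gamma$ and $B_\gamma$ of weight $-\gamma$. Taking traces gives
\[
[x,T_V(z)]=\sum_\gamma(q_j^{\pm2}X_\gamma k_j-k_jX_\gamma)\tr(xB_\gamma).
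\]
Only the terms with $\gamma\in\pm\alpha_j+\Z\delta$ contribute, and for these $k_jX_\gamma=q_j^{\pm2}X_\gamma k_j$. So the commutator vanishes. Clearly $T_V(z)$ also commutes with $U^0$.
\end{proof}

\subsection{The main theorem}
Suppose that $\zeta$ is a root of unity of order $\ell$. Put
\[
d_i=\lcm(\ell,r_i),\qquad \ell_i=d_i/r_i ,
\]
so that $\ell_i$ is the order of $\zeta^{r_i}$. Let $L_i$ be the simple module with highest $\ell$-weight $\prod_{s=0}^{\ell_i-1}Y_{i,\zeta^{sr_i}}$. Since $L_i(\zeta)\cong L_i$, there is a unique operator $\phi$ on $L_i$ which satisfies \eqref{eq:phi} and fixes the highest weight vector, and $\phi^\ell=1$. We write $T_i[n]=T_{L_i}[n]$, and call the elements
\[
T_i[n],\qquad i\in I,\quad n\in d_i\Z,
\]
the \emph{generators}. At the critical level $L_i=V_{i,1}$, $\phi=1$ and $d_i=r_i$. If $\zeta$ is not a root of unity, we agree that there are no generators.

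Let $\cB(m',m)$ be the finite set of monomials in the generators with $n\ne0$, in which the positive indices $n$ add up to $m'$ and the negative ones to $-m$.

\begin{theo}\label{th:main}
Let $\g$ be any affine Lie algebra, and let $\kappa\in\K^*$.
\begin{enumerate}
\item If $\zeta$ is not a root of unity, then $\cZ=\K$.
\item If $\zeta$ is a root of unity, then $\cZ$ is the completed polynomial algebra on the generators. That is, every central element of weight $-n\delta$ has a unique expansion
\[
\sum_{m\geq\max(0,-n)}\ \sum_{\bT\in\cB(m+n,m)}F_{\bT}\big((T_i[0])_{i\in I}\big)\,\bT
\]
with polynomials $F_\bT$, and every such series converges to an element of $\cZ$.
\item For $\epsilon\ne1$ there are no non-zero $\epsilon$-central elements.
\end{enumerate}
\end{theo}

\begin{rem}
One may prefer the smaller completion in which a series has only finitely many terms for each value of $\deg\mu$. The series in part (2) belong to it, so it has the same centre.
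\end{rem}

\section{Leading terms of central elements}

We prove Theorem \ref{th:main} in this section. A statement about \emph{generic} $\lambda\in\TT$ refers to the generic point of $\TT$, that is, to scalars in the fraction field of $U^0$. When it concerns finitely many weight spaces, it then holds outside a proper closed subset of $\TT$.

\subsection{Singular vectors}
Let $M(\lambda)=U^-v_\lambda$ be the Verma module, and put
\[
\Sing_\mu(\lambda)=\{u\in U^-_{-\mu}\mid e_juv_\lambda=0\ \text{ for all }j\in\hI\}.
\]

\begin{lem}\label{lem:sing}
For generic $\lambda$, the space $\Sing_\mu(\lambda)$ is zero unless $\mu\in\Z\delta$, and $\dim\Sing_{n\delta}(\lambda)\le|\cB(n,0)|$.
\end{lem}

\begin{proof}
Attach to $u\in U^-_{-\mu}$ the functional $\tau=\langle\,\cdot\,,u\rangle$ on $U^+_\mu$. The commutator $[e_j,u]$ is expressed by the two skew derivations adjoint to left and right multiplication by $e_j$; see \cite[6.15, 6.17]{Ja} and \cite[3.1.6]{Lu}. This formula shows that $u$ is singular if and only if $\tau(xe_j)=p^{-\alpha_j}(\lambda)\,q^{-(\mu,\alpha_j)}\tau(e_jx)$ for all $x$ and $j$. In that case
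\begin{equation}\label{eq:trace}
\tau(xx')=p^{-\gamma}(\lambda)\,q^{-(\mu,\gamma)}\,\tau(x'x)\qquad\text{for }x\in U^+,\ x'\in U^+_\gamma .
\end{equation}
Take $x=1$. If $u\ne0$, we obtain $p^{-\mu}(\lambda)=q^{(\mu,\mu)}$, which for generic $\lambda$ forces $\mu\in\Z\delta$.

Now let $\mu=n\delta$. Choose a basis of $U^+_\mu$ consisting of products $x_>x_\im x_<$ of homogeneous elements of the three subalgebras. If such a product does not lie in $U^+_\im$, then $\beta=\overline{\wt x_>}$ is a non-zero element of $Q_+$, and \eqref{eq:trace} gives
\[
\tau(x_>x_\im x_<)=\zeta^{s}\,p^\beta(\lambda)\,\tau(x_\im x_<x_>)
\]
for an integer $s$. Expand $x_\im x_<x_>$ in the basis; the coefficients do not depend on $\lambda$. Suppose that $\tau$ vanishes on $U^+_\im$. Then the vector of its remaining values is fixed by a matrix $B$ whose entries are polynomials in the $p^{\alpha_i}(\lambda)$, $i\in I$, without constant term. Since $\det(1-B)$ is a non-zero polynomial, $\tau=0$. So $\tau$ is determined by its restriction to $U^+_\im$.

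Finally, $U^+_\im$ is commutative, so \eqref{eq:trace} gives $(1-\zeta^m)\,\tau(x\,h_i[m])=0$ for $x\in U^+_\im$. Thus $\tau$ is determined by its values on the monomials of degree $n$ in those $h_i[m]$ for which $\zeta^m=1$. There are $|\cB(n,0)|$ such monomials.
\end{proof}

\subsection{Independence on a closed chamber}\label{sect:chamber}
In this subsection $\zeta$ is a root of unity. Let $p$ denote the $U^0$-valued operator which acts on $V_\nu$ by $p^\nu$. For $n\in d_i\Z_{\ge0}$ put
\begin{equation}\label{eq:u}
u_i[n]=\sum_{\gamma_b=n\delta}\tr_{L_i}(x_b\,\phi\,p)\,y_b\ \in\ U^-_{-n\delta}\otimes U^0 .
\end{equation}
By \eqref{eq:T}, $T_i[n]v_\lambda=u_i[n](\lambda)v_\lambda$. Hence the $u_i[n](\lambda)$ commute with one another, and all monomials in them are singular vectors. Define
\[
\TT_+=\{\lambda\in\TT(\K)\mid\val p^{\alpha_i}(\lambda)\le0\ \text{ for all }i\in I\}.
\]

\begin{lem}\label{lem:height}
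Let $\xi$ be an $\ell$-weight of $L_i$ which is invariant under the substitution $Y_{j,a}\mapsto Y_{j,\zeta^{r_j}a}$. If $\xi$ is not the highest $\ell$-weight, then it involves only variables of positive height.
\end{lem}

\begin{proof}
First consider an $\ell$-weight $\xi=Y_{i,1}\prod_{x\in\mathcal S}A_x^{-1}$ of $V_{i,1}$, where $\mathcal S$ is a non-empty multiset. Let $x=(j,a)$ be an element of $\mathcal S$ of least height, and apply (F4) to the node $j$. The $A$'s are multiplicatively independent, so $\mathcal S=\mathcal S'\sqcup S$ with $\xi'=Y_{i,1}\prod_{x'\in\mathcal S'}A_{x'}^{-1}$. By (F3) and the choice of $x$,
\[
\xi'_{j,a}=\delta_{x,(i,1)}-\operatorname{mult}_{\mathcal S'}(x).
\]
By (F4), $\operatorname{mult}_S(x)\le\xi'_{j,a}$. Hence $\operatorname{mult}_{\mathcal S}(x)\le\delta_{x,(i,1)}$. So $(i,1)$ occurs once in $\mathcal S$, and all other elements have positive height. By (F3), $\xi$ involves only variables of positive height.

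By (F2), an $\ell$-weight of $L_i$ is therefore a product of some of the $Y_{i,\zeta^{sr_i}}$ and of variables of positive height, and all the $Y_{i,\zeta^{sr_i}}$ occur only in the highest $\ell$-weight. The substitution preserves heights and permutes these $\ell_i$ variables cyclically. So an invariant $\ell$-weight contains all of them or none.
\end{proof}

The operator $\phi$ permutes the generalised eigenspaces $V_\xi$, and preserves exactly those with invariant $\xi$. Let $t_\xi$ be the trace of $\phi$ on $V_\xi$ if $\xi$ is invariant, and $0$ otherwise. For any polynomial $x$ in the $h_j[m]$ and $\eta_j[m]$,
\begin{equation}\label{eq:twined}
\tr_V(x\,\phi\,p)=\sum_\xi t_\xi\,p^{\wt\xi}\,\xi(x).
\end{equation}
Indeed, if $\xi$ is invariant, then $\phi$ preserves the filtration of $V_\xi$ by the powers of the kernel of $\xi$, and $x-\xi(x)$ acts by zero on the associated graded space.

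\begin{lem}\label{lem:indep}
For every $\lambda\in\TT_+$, the elements $\varpi(u_i[n](\lambda))$, where $i\in I$ and $n\in d_i\Z_{>0}$, are algebraically independent.
\end{lem}

\begin{proof}
By \eqref{eq:Theta} and \eqref{eq:twined}, $\varpi(u_i[n])$ is the coefficient of $z^n$ in
\[
\sum_\xi t_\xi\,p^{\wt\xi}\exp\Big(\sum_{j,m}\xi(h_j[m])\,\eta_j[m]\,z^m\Big),
\]
the sum being over the invariant $\ell$-weights of $L_i$. For these, $\xi(h_j[m])=0$ unless $d_j\mid m$. Hence
\[
\varpi(u_i[n])=\sum_{j:\ d_j\mid n}J_{ij}\,b_{j,n}\,\eta_j[n]+\big(\text{a polynomial in the $\eta_j[m]$ with $m<n$}\big),
\]
where
\[
J_{ij}=\sum_\xi t_\xi\,p^{\wt\xi}\sum_a\xi_{j,a}\,a^{n/r_j}.
\]
It suffices to show that for each $n$ the square matrix $(J_{ij}(\lambda))$, indexed by the nodes with $d_i\mid n$, is invertible.

Divide its $i$-th row by $p^{\ell_i\omega_i}(\lambda)$. The highest $\ell$-weight of $L_i$ contributes $\ell_i\delta_{ij}$. Consider any other invariant $\xi$. We have $\val t_\xi\ge0$, because $t_\xi$ is a sum of roots of unity. We have $\val p^{\wt\xi-\ell_i\omega_i}(\lambda)\ge0$, because $\lambda\in\TT_+$. And $\val a>0$ whenever $\xi_{j,a}\ne0$, by Lemma \ref{lem:height}. So the matrix is congruent to $(\ell_i\delta_{ij})$ modulo the maximal ideal of the valuation ring. The residue field has characteristic zero, so the matrix is invertible.
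\end{proof}

The set $\TT_+$ is non-empty, so the independence also holds generically. Together with Lemma \ref{lem:sing}, this gives the following.

\begin{coro}\label{cor:basis}
The monomials of degree $n$ in the $u_i[m](\lambda)$, $m>0$, are linearly independent for every $\lambda\in\TT_+$. For generic $\lambda$ they form a basis of $\Sing_{n\delta}(\lambda)$.
\end{coro}

By Lemma \ref{lem:sing}, the corollary also holds when $\zeta$ is not a root of unity. The only monomial is then $1$.

\subsection{Leading terms}
Let $C\in\hU$ have weight $-n\delta$, and write $C=\sum_\mu C_\mu$ with $C_\mu\in U^-_{-\mu-n\delta}U^0U^+_\mu$. We say that $C$ has \emph{order at least $m$} if $C_\mu=0$ unless $\mu\in m\delta+\hQ_+$. We then regard
\[
\sigma_m(C):=C_{m\delta}
\]
as a regular function on $\TT$ with values in $U^-_{-(m+n)\delta}\otimes U^+_{m\delta}$. There is no ambiguity in the position of $U^0$, since it commutes with elements of weight in $\Z\delta$.

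If $C=\sum y\,k\,x$ and $C'=\sum y'k'x'$ is central, then
\begin{equation}\label{eq:product}
CC'=\sum y\,k\,C'x=\sum y\,k\,y'k'\,x'x .
\end{equation}
So lower bounds for orders add, and leading terms multiply, with the opposite product on $U^+$.

\begin{lem}\label{lem:lead}
Let $\bT\in\cB(m',m)$. Then $\bT$ has order at least $m$, and $\sigma_m(\bT)$ is a non-zero constant times $u'\otimes\omega(u)$. Here $u'$ is the product of the $u_i[n]$ over the factors $T_i[n]$ of $\bT$ with $n>0$, and $u$ is the product of the $u_i[n]$ over its factors $T_i[-n]$ with $n>0$.
\end{lem}

\begin{proof}
By \eqref{eq:product} it suffices to treat one generator. Clearly $\sigma_0(T_i[n])=u_i[n]\otimes1$ for $n\ge0$. For $n>0$, formula \eqref{eq:T} shows that $T_i[-n]$ has order at least $n$, with leading term
\[
\kappa^n\sum_{\gamma_a=n\delta}\tr_{L_i}(y_a\phi p)\ 1\otimes x_a .
\]
Let $L_i'$ be the dual space of $L_i$, on which $x$ acts by the transpose of $\omega(x)$. The transpose $\phi'$ of $\phi$ satisfies \eqref{eq:phi} on $L_i'$, and fixes the highest weight vector. By the symmetry of $\Theta$ under $\omega$,
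\[
\sum_{\gamma_a=n\delta}\tr_{L_i}(y_a\phi p)\,\omega(x_a)=\sum_{\gamma_a=n\delta}\tr_{L_i'}(x_a\phi'p)\,y_a .
\]
The module $L_i'$ is simple of highest weight $\ell_i\omega_i$, and $L_i'(\zeta)\cong L_i'$. So its highest $\ell$-weight is a product of $\ell_i$ variables $Y_{i,a}$ forming one orbit under multiplication of $a$ by $\zeta^{r_i}$. Thus $L_i'\cong L_i(c)$ for some $c$, and the last sum is $c^nu_i[n]$.
\end{proof}

\begin{lem}\label{lem:expand}
Let $C\ne0$ be $\epsilon$-central of weight $-n\delta$. There is an $m$ such that $C$ has order at least $m$ and $\sigma_m(C)\ne0$. Moreover
\begin{equation}\label{eq:expand}
\sigma_m(C)=\sum_{\bT\in\cB(m+n,m)}c_\bT\,\sigma_m(\bT)
\end{equation}
for unique rational functions $c_\bT$ on $\TT$, and these are regular at every point of $\TT_+$.
\end{lem}

\begin{proof}
Let $\mu$ be minimal with $C_\mu\ne0$, and write $C_\mu=\sum y\,k\,x$. Take the component of the equation $e_jC=\pm Ce_j$ in $U^-U^0U^+_\mu$. Since $C_{\mu-\alpha_j}=0$, it reads $\sum[e_j,y]\,k\otimes x=0$. Hence $C_\mu(\lambda)\in\Sing_{\mu+n\delta}(\lambda)\otimes U^+_\mu$ for all $\lambda$. By Lemma \ref{lem:sing}, $\mu$ is a multiple of $\delta$. This holds for every minimal $\mu$, so there is only one, say $m\delta$, and $C$ has order at least $m$.

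The same argument applied to $\omega(C)$ shows that
\[
\sigma_m(C)(\lambda)\in\Sing_{(m+n)\delta}(\lambda)\otimes\omega\big(\Sing_{m\delta}(\lambda)\big).
\]
By Corollary \ref{cor:basis} and Lemma \ref{lem:lead}, the $\sigma_m(\bT)(\lambda)$ form a basis of this space for generic $\lambda$. This gives \eqref{eq:expand}. They are linearly independent at each point of $\TT_+$, so Cramer's rule shows that the $c_\bT$ are regular there.
\end{proof}

\subsection{Invariance of the coefficients}
For $j\in\hI$, define automorphisms $s_j$ and $\iota_j$ of $U^0$ by
\[
s_j\big(q^{\rho(\nu)}k_\nu\big)=q^{\rho(s_j\nu)}k_{s_j\nu},\qquad
\iota_j(k_\nu)=(-1)^{(\nu,\alpha_j^\vee)}k_\nu .
\]
In particular $s_j(p^\nu)=p^{s_j\nu}$.

\begin{lem}\label{lem:inv}
In the situation of Lemma \ref{lem:expand}, we have $\epsilon=1$, and each $c_\bT$ is invariant under all the $s_j$ and $\iota_j$.
\end{lem}

\begin{proof}
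Fix $j$. For $\mu=\sum\mu_l\alpha_l$ put $|\mu|=\sum_{l\ne j}\mu_l$, and let $d=|m\delta|$. The graded $U^+$-module
\[
E=U^+\Big/\Big(U^+e_j+\sum_{|\mu|>d}U^+_\mu\Big)
\]
is finite dimensional by the Serre relations. Let $N(\lambda)$ be the $U$-module generated by a vector $v$ of weight $\lambda$ with the relations $e_jv=0$ and $U^+_\mu v=0$ for $|\mu|>d$. As a vector space it is $U^-\otimes E$.

\emph{Step 1.} We claim that wherever the $c_\bT$ are regular,
\begin{equation}\label{eq:onN}
Cv=\sum_\bT c_\bT(\lambda)\,\bT v\qquad\text{in }N(\lambda).
\end{equation}
Both sides are regular in $\lambda$, so we may take $\lambda$ generic. An element of order at least $m$ kills $e_lv$ for $l\ne j$, and $e_jv=0$. Hence $Cv$ and the $\bT v$ are killed by all the $e_l$. They lie in the submodule $N^0$, where
\[
N^s=U^-\otimes\bigoplus_{s'\ge s}E_{m\delta+s'\alpha_j}.
\]
Each $N^s/N^{s+1}$ is a direct sum of generic Verma modules. By \eqref{eq:expand}, the difference of the two sides of \eqref{eq:onN} lies in $N^1$. If it lies in $N^s$ with $s\ge1$, its image in $N^s/N^{s+1}$ is a singular vector with components in $U^-_{-(m+n)\delta-s\alpha_j}$. This image vanishes by Lemma \ref{lem:sing}. So the difference is zero.

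\emph{Step 2.} For generic $\lambda$ the vectors $\bT v$ are linearly independent. Their images in $N^0/N^1$ are the $\sigma_m(\bT)(\lambda)$, with the second factor taken modulo $U^+e_j$. So it suffices to show that $\Sing_{m\delta}(\lambda)\cap f_jU^-=0$. Suppose that $e_jf_jw=0$ for a non-zero weight vector $w\in M(\lambda)$, and let $s$ be maximal with $e_j^sw\ne0$. Then
\[
0=e_j^{s+1}f_jw=[s+1]_{q_j}\,\frac{q_j^{-s}k_j-q_j^{s}k_j^{-1}}{q_j-q_j^{-1}}\,e_j^sw ,
\]
which is impossible for generic $\lambda$.

\emph{Step 3.} Let $\lambda(k_j)=\pm q_j^{D-1}$ for a positive integer $D$, and define $\lambda'$ by $\lambda'(k_\nu)=q^{-D(\nu,\alpha_j)}\lambda(k_\nu)$. The vector $v'=f_j^Dv\in N(\lambda)$ has weight $\lambda'$. It is killed by $e_j$, and by $U^+_\mu$ for $|\mu|>d$. So it defines a homomorphism $N(\lambda')\to N(\lambda)$. For $x\in E_\mu$, this map sends $y\otimes x$ to $yf_j^D\otimes x$ plus terms in the spaces $U^-\otimes E_{\mu-s\alpha_j}$ with $s>0$. It is injective, because $U^-$ has no zero divisors.

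Applying \eqref{eq:onN} in both modules, we obtain
\[
\sum_\bT c_\bT(\lambda')\,\bT v'=Cv'=\epsilon(\alpha_j)^Df_j^D\,Cv=\epsilon(\alpha_j)^D\sum_\bT c_\bT(\lambda)\,\bT v' .
\]
By Step 2 and the injectivity,
\[
c_\bT(\lambda')=\epsilon(\alpha_j)^D\,c_\bT(\lambda),
\]
provided that $\lambda$ and $\lambda'$ avoid a certain proper closed subset of $\TT$, independent of $D$.

For a function $F$ on $\TT$, the value $F(\lambda')$ is $(s_jF)(\lambda)$ in the case of the upper sign, and $(s_j\iota_jF)(\lambda)$ in the case of the lower sign. For each sign and each parity of $D$, the points $\lambda$ in question are Zariski dense in $\TT$. The upper sign with $D$ even gives $s_jc_\bT=c_\bT$. The upper sign with $D$ odd then gives $\epsilon(\alpha_j)=1$, since some $c_\bT$ is non-zero. The lower sign gives $\iota_jc_\bT=c_\bT$.
\end{proof}

\begin{lem}\label{lem:R}
Let $R\subset U^0$ be the subalgebra of elements invariant under all the $s_j$ and $\iota_j$. If $\zeta$ is not a root of unity, then $R=\K$. Otherwise $R$ is the polynomial algebra on the $u_i[0]$, $i\in I$.
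\end{lem}

\begin{proof}
By the definition of $P$, the invariants of the $\iota_j$ are spanned by the $p^\nu$ with $\nu\in P$. Since $s_0\nu=s_\theta\nu+(\nu,\theta^\vee)\delta$, we have $s_0(p^\nu)=\zeta^{-(\nu,\theta^\vee)}p^{s_\theta\nu}$. So $R$ consists of the $W$-invariant combinations of those $p^\nu$ for which $\zeta^{(\nu,w\theta^\vee)}=1$ for all $w\in W$. If $\zeta$ is not a root of unity, this forces $\nu=0$. Otherwise, by \eqref{eq:lattice}, it means that $\nu\in\bigoplus_i\Z\ell_i\omega_i$.

Lemma \ref{lem:inv} applied to $T_i[0]$ shows that $u_i[0]\in R$. By \eqref{eq:u}, $u_i[0]$ is $p^{\ell_i\omega_i}$ plus terms of lower weight. So the monomials in the $u_i[0]$ are related unitriangularly to the basis of $R$ formed by the orbit sums.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
Part (3) is contained in Lemma \ref{lem:inv}. Let $C\ne0$ be central of weight $-n\delta$, and take $m$ and $c_\bT$ as in Lemma \ref{lem:expand}.

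The set of poles of $c_\bT$ is stable under $W$ by Lemma \ref{lem:inv}, and it does not meet $\TT_+$. But every $W$-orbit in $\TT(\K)$ meets $\TT_+$, since the real linear form $\nu\mapsto\val p^\nu(\lambda)$ has an antidominant $W$-conjugate. Hence $c_\bT$ has no poles, and so it belongs to $R$.

By Lemma \ref{lem:R}, $c_\bT=F_\bT((u_i[0])_{i\in I})$ for a unique polynomial $F_\bT$. By \eqref{eq:product}, the central element
\[
C-\sum_{\bT\in\cB(m+n,m)}F_\bT\big((T_i[0])_{i\in I}\big)\,\bT
\]
has order at least $m$, and its $\sigma_m$ vanishes. By Lemma \ref{lem:expand} it has order at least $m+1$. Repeating the argument, we obtain the required expansion.

Any series of this form converges in $\hU$, because its $m$-th term has order at least $m$, and its sum is central. If the series is not identically zero, its first non-zero term has a non-zero leading term, by Corollary \ref{cor:basis} and Lemmas \ref{lem:lead} and \ref{lem:R}. This proves uniqueness, and hence part (2). If $\zeta$ is not a root of unity, the only monomial is $1$ and $R=\K$, which gives part (1). \qed

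\section{Vertex operator realisation of the centre}

In this section $\zeta$ is a root of unity. Consider the commutative algebra
\[
\mathcal H=\bigoplus_{n\in\Z}\ \prod_{m\ge0}\ (U^-_\im)_{-(m+n)\delta}\otimes U^0\otimes(U^+_\im)_{m\delta},
\]
and the continuous linear map $\pi:\hU\to\mathcal H$ with $\pi(y\,k\,x)=\varpi(y)\otimes k\otimes\varpi(x)$. This is a Harish-Chandra projection of the kind considered in \cite{FR2,FJMR}. In the notation of (F1), put $\tilde h_i[n]=\kappa^n\sum_jb'_{ij,n}h_j[n]$, and define commuting vertex operators with coefficients in $\mathcal H$ by
\[
\bY_i(w)=p^{\omega_i}\exp\Big(\sum_{n\in r_i\Z_{>0}}b_{i,n}\,\eta_i[n]\,w^{n/r_i}\Big)\exp\Big(\sum_{n\in r_i\Z_{>0}}\tilde h_i[n]\,w^{-n/r_i}\Big).
\]

\begin{theo}\label{th:miura}
The restriction of $\pi$ to $\cZ$ is an injective algebra homomorphism, and
\begin{equation}\label{eq:miura}
\pi(T_V(z))=\sum_\xi t_\xi\prod_{i,a}\bY_i(az^{r_i})^{\xi_{i,a}} .
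\end{equation}
At the critical level, with $\phi=1$, the right hand side is the $q$-character of $V$ with $Y_{i,a}$ replaced by $\bY_i(az^{r_i})$. The centre is then isomorphic to the closed subalgebra of $\mathcal H$ generated by the Fourier coefficients of the $q$-characters of the fundamental modules.
\end{theo}

\begin{proof}
Consider a term $y\,k\,y'k'\,x'x$ of \eqref{eq:product}, and let $\beta=\overline{\wt x}=-\overline{\wt y}$. If $\beta\ne0$, then either $\beta\notin-Q_+$ or $\beta\notin Q_+$. By \eqref{eq:varpi}, $\varpi(yy')=0$ in the first case and $\varpi(x'x)=0$ in the second. So only the terms with $\beta=0$ survive under $\pi$, and in these $x'$ and $y'$ must also have weights in $\Z\delta$. On such elements $\varpi$ is multiplicative. Hence $\pi(CC')=\pi(C)\pi(C')$.

Applying $\pi$ to \eqref{eq:T}, and using \eqref{eq:Theta} and \eqref{eq:twined}, we get
\[
\pi(T_V(z))=\sum_\xi t_\xi\,p^{\wt\xi}\exp\Big(\sum_{i,n}\xi(h_i[n])\,\eta_i[n]\,z^n+\sum_{i,n}\xi(\eta_i[n])\,h_i[n]\,\kappa^nz^{-n}\Big).
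\]
By (F1) this is \eqref{eq:miura}.

For injectivity, by Theorem \ref{th:main} it suffices to show that the leading terms of the images of the generators are algebraically independent. For $n=0$ this is Lemma \ref{lem:R}. For $n>0$ the leading terms are polynomials in the $\eta_j[m]$, and are independent over the fraction field of $U^0$ by Lemma \ref{lem:indep}. For $n<0$ they are polynomials in the $\tilde h_j[m]$, and the computation in Lemma \ref{lem:indep} applies with $a^{n/r_j}$ now a negative power of $a$. After dividing the $i$-th row by $p^{\ell_i\omega_i}$, the Jacobian matrix has entries polynomial in the $p^{-\alpha_l}$, with constant term $(\ell_i\delta_{ij})$. So it is generically invertible. This comparison of leading terms also shows that $\pi$ preserves orders on $\cZ$, so that its image is closed.
\end{proof}

In untwisted types, the algebra generated by the Fourier coefficients of the $q$-characters is the commutative algebra underlying the classical $q$-deformed $W$-algebra of \cite{FR1,FR2}, and \eqref{eq:miura} is the $q$-Miura transformation.

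\begin{example}
Let $\g=A_1^{(1)}$ with $(\alpha_1,\alpha_1)=2$, so that $\zeta=\kappa^2q^4$. For $\kappa=\pm q^{-2}$, the centre is generated by the coefficients of $\bY(z)+\bY(q^2z)^{-1}$. For $\kappa=\pm\sqrt{-1}\,q^{-2}$ we have $\zeta=-1$ and $L_1=V_{1,1}\otimes V_{1,-1}$. Only the two extreme $\ell$-weights of $L_1$ are invariant, and the centre is generated by the coefficients of
\[
\bY(z)\bY(-z)+\bY(q^2z)^{-1}\bY(-q^2z)^{-1}.
\]
\end{example}

\section{Centres of quantum affine superalgebras}

Let $\s$ be one of the superalgebras \eqref{eq:series}, with $n\ge2$ in the two twisted series. Let $\g$ be the affine Lie algebra with the same Cartan matrix:
\[
\begin{array}{c|c|c|c}
\s&\osp(1|2n)^{(1)}&\Sl(1|2n)^{(2)}&\osp(2|2n)^{(2)}\\ \hline
\g&A_{2n}^{(2)}&B_n^{(1)}&D_{n+1}^{(2)}\\ \hline
\rho(\delta)&2n+1&2n-1&n
\end{array}
\]
We normalise the form by $(\alpha_n,\alpha_n)=1$. Then $Q=\Z^n$ has an orthonormal basis $(\varepsilon_i)$ with $\alpha_i=\varepsilon_i-\varepsilon_{i+1}$, where $\varepsilon_{n+1}=0$, and $2P\subset Q$.

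Let $U_q(\s)$ be the quantum affine superalgebra of \cite[\S2.1]{XZ1}, with generators $e_j,f_j,k_j^{\pm1}$. Let $\hU(\s)$ be its completion at level $k_\delta=\kappa$, defined as before, and let $\zeta=\kappa^2q^{2\rho(\delta)}$. We call an element \emph{anticentral} if it commutes with the even generators and anticommutes with the odd ones; compare \cite{Go}.

The group $G=Q/2Q$ acts faithfully on all the algebras concerned: the class $\varsigma_\nu$ of $\nu$ multiplies an element of weight $\gamma$ by $(-1)^{(\nu,\gamma)}$. The parity automorphism of $U_q(\s)$ is $\varsigma=\varsigma_{\varepsilon_1+\dots+\varepsilon_n}$. Let $t^{1/2}=\sqrt{-1}\,q^{1/2}$, and let $U_t^Q(\g)\subset U_t(\g)$ be the subalgebra generated by the $e_j,f_j,k_j^{\pm1}$. By \cite{Zh,XZ2}, in the form stated in \cite[Lemma 3.1]{XZ1}, there is an isomorphism of smash products
\[
\psi:U_q(\s)\rtimes G\longrightarrow U^Q_t(\g)\rtimes G
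\]
which is the identity on $G$. Up to a rescaling of the generators, it is given by
\[
e_j\mapsto a_je_j,\qquad f_j\mapsto a_j\varsigma_{\bar\alpha_j}f_j,\qquad k_j\mapsto\varsigma_{\bar\alpha_j}k_j .
\]
Here $a_i=\varsigma_{\varepsilon_{i+1}}$ for $i\in I$, and $a_0$ is $1$, $\varsigma_{\varepsilon_2}$ and $\varsigma_{\varepsilon_2+\dots+\varepsilon_n}$ in the three cases. The map $\psi$ fixes $k_\delta$ and extends to the completions. Since $\rho(\delta)$ is an integer, $t$ and $q$ give the same $\zeta$. When $\zeta$ is a root of unity, we take $\ell_i$, $d_i$ and $T_i[m]$ to be those of $U_t(\g)$.

\begin{theo}\label{th:super}
If $\zeta$ is not a root of unity, the centre of $\hU(\s)$ is $\K$. If $\zeta$ is a root of unity, the central and anticentral elements together span the completed polynomial algebra on elements $S_i[m]$, where $i\in I$ and $m\in d_i\Z$.
\begin{enumerate}
\item If $\s=\osp(1|2n)^{(1)}$ or $\ell_n$ is even, all the $S_i[m]$ are central, and this algebra is the centre.
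\item Otherwise the $S_n[m]$ are anticentral and the other generators are central. The centre consists of the series which are even in the $S_n[m]$.
\end{enumerate}
\end{theo}

\begin{proof}
Let $\sum_{g\in G}C_g\,g$ be central in the completion of $U_t^Q(\g)\rtimes G$. Then $C_g$ is $\epsilon$-central for the character by which $g$ acts. (It has weights in $\Z\delta$, so it commutes with all the $k_\nu$.) By Theorem \ref{th:main}(3), $C_g=0$ for $g\ne1$. Conversely, the elements \eqref{eq:T} lie in the completion of $U_t^Q(\g)$ because $2P\subset Q$, and they commute with $G$. So the completed smash product has centre $\cZ$.

An element $S\in\hU(\s)$ is therefore central if and only if $\psi(S)\in\cZ$, and anticentral if and only if $\psi(S)\varsigma\in\cZ$. This proves the first assertion.

Let $a:\hQ\to G$ be the homomorphism with $a(\alpha_j)=a_j$. From the list above, $a(\delta)=1$ in all three cases. The preimage under $\psi$ of a term $y\,k_{\gamma-2\nu}\,x$ of \eqref{eq:T}, with $\wt x=\gamma$ and $\wt y=-\gamma'$, is an element of $\hU(\s)$ multiplied by
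\[
a(\gamma')\,\varsigma_{\bar\gamma'}\cdot\varsigma_{\bar\gamma-2\nu}\cdot a(\gamma)=\varsigma_{2\nu}.
\]
The equality holds because $\gamma'-\gamma\in\Z\delta$. For every weight $\nu$ of $L_i$ we have $\varsigma_{2\nu}=\varsigma_{2\ell_i\omega_i}$. Hence
\[
T_i[m]=\psi(S_i[m])\,\varsigma_{2\ell_i\omega_i}\qquad\text{with }S_i[m]\in\hU(\s).
\]
Now $\omega_i\in Q$, except when $i=n$ and $\g$ is $B_n^{(1)}$ or $D_{n+1}^{(2)}$, in which case $\varsigma_{2\omega_n}=\varsigma$. The remaining assertions follow from Theorem \ref{th:main}(2).
\end{proof}

\begin{rem}
At the critical level $\ell_n=1$, so case (2) occurs for both twisted series. The anticentral field comes from the spinor module of $U_t(\g)$. Under $\psi$, spinor modules correspond to the modules of spinoral type studied in \cite[\S4.1]{XZ1}, which have no classical limit.
\end{rem}

\end{document}
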